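\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
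\numberwithin{equation}{section}

\begin{document}

\title[Harmonic Maass forms and Heegner cycles]{Harmonic weak Maass forms, Heegner cycles and $p$-adic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fourier coefficients, in a fixed square class, of harmonic Maass forms of negative half-integral weight. We prove that they are algebraic, and even integral away from the level, whenever the associated Heegner cycle on a Kuga--Sato variety is algebraically equivalent to zero. Conversely, for forms attached to newforms, integrality forces the $p$-adic Abel--Jacobi invariant of the cycle to vanish at every good non-ordinary prime. We also prove a $p$-adic version of the period formula of Alfes-Neumann, Bruinier and Schwagenscheidt.
\end{abstract}

\maketitle

\section{Introduction}

A weakly holomorphic modular form of negative weight with integral principal part has rational Fourier coefficients with bounded denominators. For the holomorphic parts of \emph{harmonic Maass forms} this is expected to fail badly, and an algebraic coefficient should have a geometric cause. In weight $\frac12$ this was made precise by Bruinier and Ono \cite{BO}. They showed that a coefficient is algebraic exactly when a twisted Heegner divisor is torsion in the Jacobian of the modular curve, that is, when a central $L$-derivative vanishes. Bruinier \cite{Br} then expressed these coefficients through periods of differentials of the third kind.

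In weight $\frac32-k$ with $k\geq2$, Alfes-Neumann, Bruinier and Schwagenscheidt \cite{ABS} proved that a coefficient is algebraic if and only if a certain canonical meromorphic modular form of weight $2k$ has algebraic coefficients, and they wrote the coefficient as a quotient of two periods. The link with geometry was left open. In \cite[Section~6]{ABS} they ask whether these conditions are equivalent to the vanishing of a \emph{Heegner cycle} in the Chow group of a Kuga--Sato variety. In the present work we prove the implication from cycles to coefficients, with a weaker hypothesis and a stronger conclusion than were asked for. We also prove a converse for this stronger conclusion in terms of the $p$-adic Abel--Jacobi map.

In the introduction we only consider $\SL_2(\Z)$. The later sections deal with $\Gamma_0(N)$ for every $N$.

\subsection{Heegner cycles and integral coefficients}
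Let $k\geq2$, and let $F\subset\R$ be a number field with ring of integers $\OO_F$. Let $H_{\frac32-k}(\OO_F)$ be the set of harmonic Maass forms $f$ of weight $\frac32-k$ in the plus space for $\Gamma_0(4)$ whose holomorphic part $f^+=\sum_nc_f^+(n)q^n$ has $c_f^+(n)\in\OO_F$ for all $n<0$. Fix a fundamental discriminant $\Delta$ with $(-1)^k\Delta<0$, and put $\chi=\left(\frac{\Delta}{\cdot}\right)$.

The coefficients of negative index determine a twisted Heegner divisor $Z_{k,\Delta}(f)$. Over each of its points, the graph of a complex multiplication gives a cycle of codimension $k$ in the Kuga--Sato variety of dimension $2k-1$. In this way the divisor gives rise to the Heegner cycle $\ZZ_{k,\Delta}(f)$, which has coefficients in $F$.

\begin{theorem}\label{intro integral}
Let $f\in H_{\frac32-k}(\OO_F)$. If $\ZZ_{k,\Delta}(f)$ is algebraically equivalent to zero, then
\[
c_f^+(n^2|\Delta|)\in\OO_F\qquad\text{for all }n\in\N.
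\]
\end{theorem}

In particular, the equivalent conditions of \cite[Theorem~1.3]{ABS} hold whenever the Heegner cycle vanishes in the Chow group. The shadow of $f$ need not be a Hecke eigenform. Read in the other direction, the theorem says that one coefficient outside $\OO_F$ certifies that the cycle is non-zero in the Griffiths group. For $F=\Q$ this can be checked by a numerical approximation, which is not the case for irrationality.

For the proof we show that an algebraic equivalence confines the cohomology class of the canonical meromorphic modular form to a subspace on which the residue map is injective. This subspace is defined over $\Qbar$ and is stable under crystalline Frobenius. The first property gives algebraicity. The second one, combined with the Hecke operators, bounds the denominators. The result for level $N$ is Theorem~\ref{integral}.

\subsection{$p$-adic periods and the Abel--Jacobi map}
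Now let $G=\sum\lambda(n)q^n\in S_{2k}$ be a normalized Hecke eigenform with coefficient field $F$. As in \cite{ABS}, suppose that the shadow of $f\in H_{\frac32-k}(\OO_F)$ corresponds to $G$ under the Shimura correspondence. By \cite[Theorem~1.4]{ABS} there is a \emph{normalized} meromorphic modular form $\zeta_f$ of weight $2k$ with poles along $Z_{k,\Delta}(f)$. We scale it to have coefficients in $F$, and then $-c_f^+(|\Delta|)$ is the quotient of a period of $\zeta_f$ by the same period of $G$.

Fix a prime $p$ and an embedding $\Qbar\hookrightarrow\Qbar_p$, and write $X^2-\lambda(p)X+p^{2k-1}=(X-\alpha)(X-\beta)$ with $|\alpha|_p<1$. With the Hecke operator normalized as in \eqref{hecke}, the form
\[
f_p:=f|T_p-\lambda(p)f
\]
is weakly holomorphic and has coefficients in $\OO_F$. The role of a closed geodesic is now played by a linear form $C_\alpha$ on de Rham cohomology on which Frobenius acts by $\alpha$. It defines $p$-adic periods $(\zeta_f,C_\alpha)$ and $(G,C_\alpha)$, see Section~\ref{periods}.

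\begin{theorem}\label{intro period}
We have $(G,C_\alpha)\neq0$ and
\[
-\frac{(\zeta_f,C_\alpha)}{(G,C_\alpha)}=\frac{1}{\chi(p)p^{k-1}-\beta}\sum_{m\geq0}\alpha^m\,c_{f_p}(p^{2m}|\Delta|).
\]
If $\ZZ_{k,\Delta}(f)$ is algebraically equivalent to zero, then this $p$-adic number equals $c_f^+(|\Delta|)$, for every $p$ and every choice of $\alpha$.
\end{theorem}

So for a trivial cycle the period quotients at all places are one and the same algebraic integer. To state the converse, note that the numbers $u_m=c_f^+(p^{2m}|\Delta|)$ satisfy
\begin{equation}\label{intro recursion}
p^{2k-1}u_{m+1}-\lambda(p)u_m+u_{m-1}=c_{f_p}(p^{2m}|\Delta|)\quad(m\geq0),\qquad u_{-1}:=\chi(p)p^{k-1}u_0.
\end{equation}
Let $\AJ_p(\ZZ_{k,\Delta}(f))(G)\in\Qbar_p$ be the value at $G$ of the $p$-adic Abel--Jacobi image of the Heegner cycle. Recall that $G$ is called \emph{non-ordinary} if $|\lambda(p)|_p<1$.

\begin{theorem}\label{intro converse}
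If $G$ is non-ordinary, then the following are equivalent.
\begin{enumerate}
\item We have $\AJ_p(\ZZ_{k,\Delta}(f))(G)=0$.
\item The recursion \eqref{intro recursion} has a bounded solution in $\Qbar_p$.
\item We have $\sum_{m\geq0}\big(\lambda(p^m)-\chi(p)p^{k-1}\lambda(p^{m-1})\big)c_{f_p}(p^{2m}|\Delta|)=0$, where $\lambda(p^{-1}):=0$.
\end{enumerate}
In particular, (1) holds if the $c_f^+(n^2|\Delta|)$ are algebraic with bounded denominators.
\end{theorem}

Eigenforms of level one are non-ordinary at $2$ and $3$ by \cite{Ha}. Hence for all $k$, $G$ and $\Delta$, and for $p=2,3$, we obtain
\[
\ZZ_{k,\Delta}(f)\sim_{\mathrm{alg}}0\quad\Longrightarrow\quad c_f^+(n^2|\Delta|)\in\OO_F\text{ for all }n\quad\Longrightarrow\quad\AJ_p(\ZZ_{k,\Delta}(f))(G)=0.
\]
The two outer conditions are expected to be equivalent, but this is not known. We also do not prove that any $c_f^+(|\Delta|)$ is transcendental, so the criterion for central $L$-derivatives proposed in \cite{ABS} remains open.

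\subsection{Related work}
For weakly holomorphic $f$, the algebraicity of the canonical form is due to Zemel \cite{Ze} when $\Delta=1$, and divisibility properties of such forms were found by L\"obrich and Schwagenscheidt \cite{LS}. Du \cite{Du} recently proved that the Heegner cycle of a weakly holomorphic form vanishes in the Chow group, as conjectured by Du and Peng \cite{DP}. Theorem~\ref{intro integral} goes from cycles to coefficients, and it does not depend on \cite{Du}.

Several ideas in the proofs come from elsewhere. The cohomological meaning of the canonical forms was worked out by Mellit \cite{Me} and by Brown and Fonseca \cite{BF}. Mellit also attached algebraic meromorphic modular forms to rational equivalences, which is the approach suggested in \cite{ABS}. Our use of algebraic equivalence is the classical coniveau argument, compare \cite{BlO}. The action of Frobenius on $q$-expansions is due to Katz \cite{Ka} and Scholl \cite{Sc1}, and it was applied to forms with poles in \cite{KS,ALS,Bo}. Kontsevich, Schwarz and Vologodsky \cite{KSV} used Frobenius in a similar way to study the integrality of instanton numbers. Limits like the series in Theorem~\ref{intro period} appear in integral weight in the work of Guerzhoy, Kent and Ono \cite{GKO}.

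\subsection{Organization of the paper}
Section~\ref{preliminaries} recalls what we need from \cite{ABS} and contains two lemmas on denominators. In Section~\ref{cycles} we compare Heegner cycles with canonical meromorphic modular forms. Theorem~\ref{intro integral} is proved in Section~\ref{frobenius}, and Theorems~\ref{intro period} and~\ref{intro converse} in Section~\ref{periods}, all for level $N$. Section~\ref{outlook} discusses what is still missing.

\section{Preliminaries}\label{preliminaries}

\subsection{Harmonic Maass forms and Heegner divisors}
We fix $N\in\N$, an integer $k\geq2$, a fundamental discriminant $\Delta$ (possibly $1$), and $\rho\in\Z/2N\Z$ with $\rho^2\equiv\Delta\pmod{4N}$. We put $\chi=\left(\frac{\Delta}{\cdot}\right)$, view $\Qbar$ inside $\C$, and let $F\subset\R$ be a number field.

Let $\widetilde\rho$ be the Weil representation of $\Mp_2(\Z)$ attached to the quadratic form $\sgn(\Delta)r^2/4N$ on $\Z/2N\Z$. Let $H_{\frac32-k}$ be the space of harmonic Maass forms of weight $\frac32-k$ for $\widetilde\rho$, as in \cite[Section~2.3]{ABS}. The operator $\xi$ maps it to cusp forms of weight $\frac12+k$, and its kernel consists of the weakly holomorphic forms. We write
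\[
f^+=\sum_{r\,(2N)}\sum_{D\gg-\infty}c_f^+(D,r)q^{D/4N}\mathfrak e_r,\qquad u_f(n):=c_f^+(n^2|\Delta|,n\rho)\quad(n\in\N).
\]
The terms with $D<0$ form the \emph{polar part} of $f$. They determine $f$, because the weight is negative. For a ring $R\subset\R$, let $H_{\frac32-k}(R)$ be the set of forms whose polar part has coefficients in $R$.

For $d<0$ let $\mathcal Q^+_{d,r}$ be the set of positive definite integral forms $Q=[Na,b,c]$ of discriminant $d$ with $b\equiv r\pmod{2N}$. Let $z_Q\in\H$ be the root of $Q(z,1)$, let $w_Q$ be half the order of its stabilizer in $\Gamma_0(N)$, and let $\chi_\Delta$ be the genus character. The twisted Heegner divisor of $f$ is
\[
Z(f):=\sum_{r\,(2N)}\sum_{D<0}c_f^+(D,r)\,|D\Delta|^{\frac{k-1}2}\sum_{Q\in\mathcal Q^+_{D|\Delta|,r\rho}/\Gamma_0(N)}\frac{\chi_\Delta(Q)}{w_Q}[z_Q].
\]

\subsection{Canonical meromorphic modular forms}
Let $\Gamma$ be a congruence subgroup. Let $a_\varrho$, for $\varrho\in\H$, be real numbers which are $\Gamma$-invariant and supported on finitely many orbits. By \cite[Proposition~1.1 and Section~3]{ABS} there is exactly one meromorphic modular form $h$ of weight $2k$ for $\Gamma$ which vanishes at the cusps and satisfies
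\begin{gather}
h(z)=a_\varrho\left(\frac{(z-\varrho)(z-\overline\varrho)}{\varrho-\overline\varrho}\right)^{-k}+O(1)\quad\text{near every }\varrho\in\H,\label{poles}\\
i^k\int_{z_0}^{\gamma z_0}h(z)\big(cz^2+(d-a)z-b\big)^{k-1}dz\in\R\quad\text{for all hyperbolic }\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma.\label{real}
\end{gather}
It is called the \emph{canonical form} of the divisor $\sum\frac{a_\varrho}{w_\varrho}[\varrho]$. By uniqueness, it does not change when $\Gamma$ is replaced by a smaller congruence subgroup. The theta lift of \cite{ABS} gives its Fourier expansion.

\begin{proposition}[{\cite[Propositions~4.1 and~4.3]{ABS}}]\label{lift}
There is a constant $\kappa\in\Qbar^\times$ such that for every $f\in H_{\frac32-k}(\R)$ the canonical form of $Z(f)$ equals $\kappa\pi^k\eta_f$, where
\[
\eta_f:=\sum_{n\geq1}n^{2k-1}\sum_{d\mid n}\chi(d)d^{-k}u_f(n/d)\,q^n.
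\]
\end{proposition}

For any series $h=\sum a(n)q^n$ we define a sequence $u_h$ on $\N$ by
\begin{equation}\label{def u}
u_h(n):=\sum_{d\mid n}\mu(d)\chi(d)d^{-k}\,(n/d)^{1-2k}a(n/d).
\end{equation}
M\"obius inversion shows that $u_{\eta_f}=u_f$.

\subsection{Hecke operators}
Let $p\nmid N$ be a prime. We write $T_p$ for $p^{2k-1}$ times the Hecke operator on $H_{\frac32-k}$ used in \cite[Section~5]{ABS}, so that
\begin{equation}\label{hecke}
c^+_{f|T_p}(D,r)=p^{2k-1}c_f^+(p^2D,pr)+p^{k-1}\left(\frac{\sgn(\Delta)D}{p}\right)c_f^+(D,r)+c_f^+(D/p^2,r/p).
\end{equation}
This operator preserves $H_{\frac32-k}(R)$, and $\xi(f|T_p)=\xi(f)|T_p$ by \cite[Proposition~7.1]{BO}. Let $P\in\Z[X]$ be the characteristic polynomial of $T_p$ on $S_{2k}(\Gamma_0(N))$. By the Shimura correspondence \cite{SZ,Sk}, the operator $P(T_p)$ annihilates $\xi(f)$. Hence $f|P(T_p)$ is weakly holomorphic.

On sequences $u$ indexed by $\N$ we define $(Vu)(n):=u(n/p)$, which is $0$ if $p\nmid n$, and
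\[
(T_pu)(n):=p^{2k-1}u(pn)+\begin{cases}u(n/p),&p\mid n,\\ \chi(p)p^{k-1}u(n),&p\nmid n.\end{cases}
\]
Comparing coefficients, and using that $\Delta$ is fundamental, we find
\begin{equation}\label{equivariance}
u_{f|T_p}=T_pu_f,\qquad u_{h|T_p}=T_pu_h,
\end{equation}
where $T_p$ acts on $h$ in weight $2k$. In particular $\eta_{f|T_p}=\eta_f|T_p$.

Let $\mathcal S$ be the space of all sequences $\N\to\Qbar_p$. For $p\nmid n$ put $\|u\|_n:=\sup_{m\geq0}|u(np^m)|_p$, and let
\[
\BB:=\{u\in\mathcal S:\|u\|_n<\infty\text{ for all $n$ prime to $p$}\}.
\]
The subspace $\BB$ is stable under $V$ and under $T_\ell$ for all primes $\ell\nmid N$. It contains every sequence supported on the integers prime to $p$. Therefore $V$ is invertible on $\mathcal S/\BB$, and
\begin{equation}\label{congruence relation}
T_p=V+p^{2k-1}V^{-1}\qquad\text{on }\mathcal S/\BB.
\end{equation}

\begin{lemma}\label{isometry}
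For $u\in\BB$ and $p\nmid n$ we have $\|P(T_p)u\|_n=\|u\|_n$.
\end{lemma}

\begin{proof}
The number $\|u\|_n$ is the Gauss norm of $\sum_mu(np^m)X^m$, and $V$ acts on this series as multiplication by $X$. The Gauss norm is multiplicative, and $P$ is monic and integral. Hence $\|P(V)u\|_n=\|u\|_n$. Since $k\geq2$, the operator $T_p-V$ has norm at most $|p|_p$, and so does $P(T_p)-P(V)$.
\end{proof}

\subsection{Weakly holomorphic modular forms}
We need a bound for the denominators of weakly holomorphic forms which does not depend on the order of the pole.

\begin{lemma}\label{weakly}
If $f\in H_{\frac32-k}(\OO_F[1/N])$ is weakly holomorphic, then all coefficients of $f$ lie in $\OO_F[1/N]$.
\end{lemma}

\begin{proof}
By \cite{Mc}, the weakly holomorphic forms have a basis with integral coefficients. So their polar parts form a subspace defined over $\Q$, and we may assume that the polar part of $f$ has coefficients in $\Z$. Then $f$ has rational coefficients with bounded denominators. Fix $p\nmid N$, and let $\|\cdot\|$ be the $p$-adic Gauss norm of $q$-expansions.

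Let $f_r$ be the components of $f$. The functions $f_r|\gamma$ with $\gamma\in\Mp_2(\Z)$ form a finite set. They are linear combinations of the components, with entries of $\widetilde\rho(\gamma)$ as coefficients. These entries become algebraic integers after multiplication by $\sqrt{2N}$, by the explicit formula in \cite{St}. Hence the polar parts of all $f_r|\gamma$ have norm at most $C:=|2|_p^{-1/2}$.

Suppose that $R:=\max\|f_r|\gamma\|$ exceeds $C$. Let $g_1,\dots,g_t$ be the distinct functions $(f_r|\gamma)^4$, and assume that exactly $\nu$ of them have norm $R^4$. Their $\nu$-th elementary symmetric function is a weakly holomorphic form of negative even weight for $\SL_2(\Z)$. It has norm $R^{4\nu}$, since one of its terms dominates the others. Its polar part has norm at most $CR^{4\nu-1}$. But in negative weight and level one there is a basis of integral $q$-series with leading coefficient $1$ and distinct negative leading exponents. So every such form has the same norm as its polar part, a contradiction.

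Thus $R\leq C<p$. As the coefficients of $f$ are rational, they are $p$-integral.
\end{proof}

\section{Heegner cycles and canonical meromorphic modular forms}\label{cycles}

\subsection{Kuga--Sato varieties}
We refer to \cite{Sc2} and \cite[Section~2 and Appendix]{BDP} for the facts in this subsection. Choose a multiple $M\geq5$ of $N$. Let $Y$ be the moduli scheme over $\Z[1/M]$ of elliptic curves with an embedding of $\mu_M$, so that $Y(\C)=\Gamma_1(M)\backslash\H$. Let $A\to Y$ be the $(2k-2)$-fold fibre power of the universal elliptic curve. Its canonical compactification $W$ is smooth and proper over $\Z[1/M]$ of relative dimension $2k-1$. The finite group generated by the translations by $\mu_M$, the sign changes and the permutations of the factors acts on $W$. We let $\epsilon$ be Scholl's projector in its group algebra.

Let $\LL$ be the $(2k-2)$-nd symmetric power of the relative $H^1$ of the universal curve. Let $\Sigma\subset Y(\Qbar)$ be a finite set of CM points, and let $B\subset A$ be the union of the fibres over $\Sigma$. In Betti, de Rham and \'etale cohomology we put
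\[
\HH_\Sigma:=\epsilon H^{2k-1}(W\setminus B)\ \subset\ \epsilon H^{2k-1}(A\setminus B)=H^1(Y\setminus\Sigma,\LL).
\]
There is an exact sequence
\begin{equation}\label{gysin}
0\longrightarrow\HH_\emptyset\longrightarrow\HH_\Sigma\stackrel{\res}{\longrightarrow}\bigoplus_{x\in\Sigma}\LL_x(-1)\longrightarrow0.
\end{equation}
The parabolic cohomology $\HH_\emptyset$ has Hodge types $(2k-1,0)$ and $(0,2k-1)$. The quotient $H^1(Y\setminus\Sigma,\LL)/\HH_\Sigma$ comes from the cusps and has type $(2k-1,2k-1)$.

Let $w_1,\dots,w_{2k-2}$ be the coordinates on the fibre $(\C/(\Z+\Z z))^{2k-2}$. To a meromorphic modular form $h$ of weight $2k$ we attach
\[
\omega_h:=(2\pi i)^{2k-1}h(z)\,dz\wedge dw_1\wedge\dots\wedge dw_{2k-2}.
\]
This form is defined over $\Qbar$ if and only if $h$ has algebraic Fourier coefficients. The classes $[\omega_h]$ of cusp forms make up $\Fil^k\HH_\emptyset$. We choose the integral basis $\mathbf x,\mathbf y$ of $H^1(\C/(\Z+\Z z))$ with $[dw]=\mathbf x-z\mathbf y$. Then $[\omega_h]$ is the class of the $\LL$-valued form $(2\pi i)^{2k-1}h(z)(\mathbf x-z\mathbf y)^{2k-2}dz$.

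Let $\Omega_\Sigma$ be the space of forms $h$ for $\Gamma_1(M)$ which vanish at the cusps and whose poles lie in $\Sigma$ and have order at most $k$. For such $h$, the form $\omega_h$ on $W$ has a pole of order at most $k$ along the smooth divisor $B$ and no other poles. Hence $[\omega_h]\in\Fil^k\HH_\Sigma$ by \cite[3.1.11]{De}. If $h$ has a pole of order $j$ at $\varrho$, then $h(z)(z-\varrho)^{j-1}dz$ has a non-zero residue there, and $j-1\leq2k-2$, so $\res[\omega_h]\neq0$. We obtain an injection
\begin{equation}\label{injection}
\Omega_\Sigma\hookrightarrow\Fil^k\HH_\Sigma,\qquad h\mapsto[\omega_h],
\end{equation}
which is defined over $\Qbar$.

\subsection{Heegner cycles}
For $Q\in\mathcal Q^+_{d,r}$ the curve $E_Q=\C/(\Z+\Z z_Q)$ has the endomorphism $\sqrt d=i\sqrt{|d|}$. Let $\Gamma_Q$ be the graph of $\sqrt d$ minus the graph of $-\sqrt d$. Then $S_Q:=\epsilon\,\Gamma_Q^{k-1}$ is a cycle on the fibre $E_Q^{2k-2}$, and it has codimension $k$ in $A$. For $f\in H_{\frac32-k}(F)$ we define the \emph{Heegner cycle}
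\[
\ZZ(f):=\sum_{r\,(2N)}\sum_{D<0}c_f^+(D,r)\sum_{Q\in\mathcal Q^+_{D|\Delta|,r\rho}/\Gamma_1(M)}\chi_\Delta(Q)S_Q.
\]
From now on $\Sigma$ is the preimage of a finite set of CM points of level $\Gamma_0(N)$, and it contains all the points $z_Q$ in this sum.

We write $\ZZ(f)\sim_{\mathrm{alg}}0$ if $\ZZ(f)$ is an $F$-linear combination of cycles which are algebraically equivalent to zero on $A_{\Qbar}$. This holds if $\ZZ(f)$ vanishes in the Chow group, or in the Griffiths group, of $W_{\Qbar}$ with coefficients in $F$. The condition does not depend on $M$. Indeed, passing to a multiple of $M$ replaces $A$ by a finite \'etale cover, and it replaces $\ZZ(f)$ by its pullback, up to translations in the fibres.

Let $\cl(\ZZ(f))\in\bigoplus_x\LL_x(-1)$ be the algebraic de Rham class of $\ZZ(f)$ as a cycle on $B$. It is defined over $\Qbar$, and it equals $(2\pi i)^{k-1}$ times the topological class.

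\begin{lemma}\label{hodge}
There is a constant $\kappa'\in\Qbar^\times$ with $\res[\omega_{\eta_f}]=\kappa'\cl(\ZZ(f))$. Moreover, $[\omega_{\eta_f}]/\kappa'$ is the unique class in $\Fil^k\HH_\Sigma\cap(2\pi i)^k\HH_{\Sigma,\R}$ with residue $\cl(\ZZ(f))$.
\end{lemma}

\begin{proof}
Put $\varrho=z_Q$, $y=\Im\varrho$ and $l=\mathbf x-\varrho\mathbf y$, so that $Q(\mathbf x,\mathbf y)=\frac{\sqrt{|d|}}{2y}\,l\,\overline l$. The graph of an endomorphism $\phi$ has topological class $\frac{i}{2y}(dw_2-\phi\,dw_1)\wedge(d\overline w_2-\overline\phi\,d\overline w_1)$. So $\Gamma_Q$ has class $\frac{\sqrt{|d|}}{y}(dw_1\wedge d\overline w_2+d\overline w_1\wedge dw_2)$, and $S_Q$ has class $(4Q(\mathbf x,\mathbf y))^{k-1}$.

On the other hand, in the coordinate $v=(z-\varrho)/(z-\overline\varrho)$ we have
\[
\left(\frac{(z-\varrho)(z-\overline\varrho)}{\varrho-\overline\varrho}\right)^{-k}(\mathbf x-z\mathbf y)^{2k-2}dz=(2iy)^{1-k}(l-v\overline l)^{2k-2}\,\frac{dv}{v^k}.
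\]
The residue at $v=0$ is $\binom{2k-2}{k-1}\big(iQ(\mathbf x,\mathbf y)/\sqrt{|d|}\big)^{k-1}$. Hence the canonical form $h_0=\kappa\pi^k\eta_f$ of $Z(f)$ satisfies
\[
\res[\omega_{h_0}]=c\cdot\cl(\ZZ(f)),\qquad c:=(2\pi i)^k\,i^{k-1}\,4^{1-k}\tbinom{2k-2}{k-1}.
\]
This gives the first claim, with $\kappa'=c/(\kappa\pi^k)$.

Since $\HH_{\emptyset,\C}=\Fil^k\HH_\emptyset\oplus(2\pi i)^k\HH_{\emptyset,\R}$, the sequence \eqref{gysin} shows that there is exactly one class $e$ as in the second claim. The difference $ce-[\omega_{h_0}]$ lies in $\Fil^k\HH_\emptyset$, so $ce=[\omega_{h_0+h}]$ for a cusp form $h$. As $e/(2\pi i)^k$ is real, the form $i^k(h_0+h)(z)(\mathbf x-z\mathbf y)^{2k-2}dz$ has a real cohomology class. Evaluating this class on closed geodesics, we see that $h_0+h$ satisfies \eqref{real} for $\Gamma_1(M)$. The uniqueness of the canonical form gives $h=0$.
\end{proof}

\begin{proposition}\label{coniveau}
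Suppose that $\ZZ(f)\sim_{\mathrm{alg}}0$. Then there is a closed subset $\Xi\subset A_{\Qbar}$ such that
\[
\NN:=\ker\big(\epsilon H^{2k-1}(A\setminus B)\to H^{2k-1}(A\setminus(B\cup\Xi))\big)
\]
is contained in $\HH_\Sigma$, meets $\HH_\emptyset$ trivially, and contains $[\omega_{\eta_f}]$. Moreover, all $u_f(n)$ are algebraic.
\end{proposition}

\begin{proof}
A cycle of dimension $k-1$ which is algebraically equivalent to zero is a sum of push-forwards of differences of two fibres of $k$-dimensional varieties in $A\times T$ over $T$, for smooth projective connected curves $T$. Such a difference is zero in the Borel--Moore homology of the variety. Taking images in $A$, we find a closed subset $\Xi$ of codimension at least $k-1$ which contains the support of $\ZZ(f)$, such that the class of $\ZZ(f)$ vanishes in $H^{2k}_\Xi(A,\R)$. We enlarge $\Xi$ so that it is stable under the finite group defining $\epsilon$. The exact sequence
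\[
H^{2k-1}_{\Xi\setminus B}(A\setminus B)\longrightarrow H^{2k}_{\Xi\cap B}(A)\longrightarrow H^{2k}_\Xi(A)
\]
then yields a class $e\in(2\pi i)^k\NN_\R$ with residue $\cl(\ZZ(f))$.

Remove from $\Xi\setminus B$ a closed subset of codimension at least $k$ in $A$, such that the remainder $\Xi^\circ$ is smooth of pure codimension $k-1$. The cohomology with supports in the removed subset vanishes in degree $2k-1$. Hence $H^{2k-1}_{\Xi\setminus B}(A\setminus B)$ injects into $H^1(\Xi^\circ)(1-k)$. So $\NN$ can only have the Hodge types $(k,k-1)$, $(k-1,k)$ and $(k,k)$. Since $k\geq2$, none of them occurs in $\HH_\emptyset$ or in $H^1(Y\setminus\Sigma,\LL)/\HH_\Sigma$. It follows that $\NN\subset\HH_\Sigma$ and $\NN\cap\HH_\emptyset=0$.

Thus $\res$ is injective on $\NN$. It is strict for the Hodge filtration, so $e\in\Fil^k\HH_\Sigma$. Now Lemma~\ref{hodge} gives $[\omega_{\eta_f}]=\kappa'e\in\NN$. In de Rham cohomology the space $\NN$, the map $\res$ and the class $\cl(\ZZ(f))$ are defined over $\Qbar$. By injectivity, so is $[\omega_{\eta_f}]$. It follows from \eqref{injection} that $\eta_f$ has algebraic coefficients.
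\end{proof}

\section{Frobenius and the integrality of Fourier coefficients}\label{frobenius}

\subsection{The action of Frobenius on Fourier expansions}
Fix a prime $p\nmid N$ and an embedding $\Qbar\hookrightarrow\Qbar_p$, and choose $M$ prime to $p$. Let $K$ be a finite extension of $\Q_p$ over which the points of $\Sigma$ and their complex multiplications are defined. Let $p^s$ be the order of its residue field. In this section and the next, $\HH_\Sigma$ denotes de Rham cohomology over $K$.

We use the comparison theorem of $p$-adic Hodge theory in the form proved in \cite{Be}. For every variety over $K$ it identifies de Rham cohomology with $D_{\mathrm{dR}}$ of \'etale cohomology, functorially in the variety. For the complement of a smooth relative divisor in a smooth proper $\OO_K$-scheme, the \'etale cohomology is crystalline, and its Frobenius is that of log-crystalline cohomology.

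A CM point $x\in\Sigma$ extends to an $\OO_K$-point of $Y$, so the last statement applies to $\HH_{\{x\}}$. By \eqref{gysin}, $\HH_\Sigma$ is the sum of its subspaces $\HH_{\{x\}}$. Hence its \'etale realization is crystalline as well, even if points of $\Sigma$ have the same reduction. The $s$-th power of Frobenius defines a $K$-linear operator $\Phi$ on $\HH_\Sigma$ which respects \eqref{gysin}. By \cite{KM}, its eigenvalues on $\HH_\emptyset$ have complex absolute value $p^{s(k-\frac12)}$, and those on the residues have absolute value $p^{sk}$. It multiplies $\cl(\ZZ(f))$ by $p^{sk}$. For $\Sigma=\emptyset$ we may take $K=\Q_p$. We write $\varphi$ for the resulting operator on $\HH_\emptyset$, and we extend it linearly to larger fields.

\begin{lemma}\label{expansion}
There is a linear map $\uu:\HH_\Sigma\to\mathcal S/\BB$, compatible with enlarging $\Sigma$ and $K$, with the following properties.
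\begin{enumerate}
\item We have $\uu([\omega_h])=u_h$ for every meromorphic modular form $h$ over $K$ which is holomorphic on $Y\setminus\Sigma$ and whose class lies in $\HH_\Sigma$.
\item We have $\uu\circ\Phi=V^s\circ\uu$. On $\HH_\emptyset$ we have $\uu\circ\varphi=V\circ\uu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the affine formal scheme obtained from the $p$-adic completion of $Y_{\OO_K}$ by removing the supersingular points and the reductions of the points of $\Sigma$. Restriction to the formal abelian scheme $A|_{\mathcal U}$ gives a map
\[
\HH_\Sigma\longrightarrow\epsilon H^{2k-1}_{\mathrm{dR}}(A|_{\mathcal U})[1/p]=\operatorname{coker}\big(\nabla:\LL(\mathcal U)\to(\LL\otimes\Omega^1)(\mathcal U)\big)[1/p].
\]
On each $\HH_{\{x\}}$ this is the restriction, in crystalline cohomology, to an open subscheme of the special fibre. So it commutes with Frobenius. On the target, Frobenius is induced by any lift to $A|_{\mathcal U}$. We take the $s$-th iterate of the division by the canonical subgroup.

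Now pull back to the Tate curve over the $p$-adic completion of $\OO_K((q))$. Its de Rham cohomology has a basis $\omega,\psi$ with $\nabla\omega=\psi\frac{dq}q$ and $\nabla\psi=0$. Division by the canonical subgroup acts by $q\mapsto q^p$, $\omega\mapsto p\omega$, $\psi\mapsto\psi$, see \cite[Appendix~2]{Ka}. Put $w=2k-2$. To a form
\[
\sum_{j=0}^w\sum_{n\in\Z}a_j(n)q^n\,\omega^j\psi^{w-j}\,\frac{dq}q
\qquad\text{we attach the sequence}\qquad
b(n):=\sum_{j=0}^w(-1)^j\frac{j!}{w!}\,\frac{a_j(n)}{n^{j+1}}\quad(n\in\N).
\]
The sequence attached to $\nabla(g\,\omega^j\psi^{w-j})$ is zero for $j\geq1$. For $j=0$ it is the sequence of coefficients of $g/w!$, which is bounded. Hence $b$ modulo $\BB$ only depends on the cohomology class. Division by the canonical subgroup replaces $a_j(n)$ by $p^{j+1}a_j(n/p)$, so it replaces $b$ by $Vb$. For $\omega_h$ with $h=\sum a(n)q^n$ we get $b(n)=n^{1-2k}a(n)$.

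We define $\uu$ as the Dirichlet convolution of $b$ with $d\mapsto\mu(d)\chi(d)d^{-k}$. This convolution commutes with $V$. It preserves $\BB$, because $\mu$ vanishes on the multiples of $p^2$. In view of \eqref{def u}, both claims follow.
\end{proof}

\subsection{Integrality}
For $N=1$ the next result contains Theorem~\ref{intro integral}.

\begin{theorem}\label{integral}
For $f\in H_{\frac32-k}(\OO_F[1/N])$ consider the following statements.
\begin{enumerate}
\item We have $\ZZ(f)\sim_{\mathrm{alg}}0$.
\item All $u_f(n)$ are algebraic, and $u_f\in\BB$ for every $p\nmid N$ and every embedding $\Qbar\hookrightarrow\Qbar_p$.
\item We have $c_f^+(n^2|\Delta|,n\rho)\in\OO_F[1/N]$ for all $n\in\N$.
\end{enumerate}
Then (1) implies (2), and (2) is equivalent to (3).
\end{theorem}

\begin{proof}
For $p\nmid N$ the form $f|P(T_p)$ is weakly holomorphic. By \eqref{equivariance} and Lemma~\ref{weakly},
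\begin{equation}\label{known integral}
P(T_p)u_f\quad\text{has values in }\OO_F[1/N].
\end{equation}

Assume (1). The $u_f(n)$ are algebraic by Proposition~\ref{coniveau}. Fix $p\nmid N$ and an embedding, and apply that proposition with $M$ prime to $p$. Take $K$ so large that $\Xi$ and $\eta_f$ are defined over it. By the functoriality of the comparison theorem, $\NN$ is $D_{\mathrm{dR}}$ of a subrepresentation of the \'etale realization of $\HH_\Sigma$. Hence $\NN$ is stable under $\Phi$. The class $(\Phi-p^{sk})[\omega_{\eta_f}]$ lies in $\NN$ and has residue zero, so it vanishes. Together with Lemma~\ref{expansion}, \eqref{congruence relation} and \eqref{known integral}, this gives the two relations
\[
(V^s-p^{sk})u_f=0,\qquad P(V+p^{2k-1}V^{-1})u_f=0\qquad\text{in }\mathcal S/\BB.
\]
The zeros of $X^s-p^{sk}$ have complex absolute value $p^k$. By Deligne's bound, the zeros of $P(X+p^{2k-1}X^{-1})$ have absolute value $p^{k-\frac12}$. So these two Laurent polynomials are coprime, and $u_f\in\BB$. This proves (2).

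Assume (2). By \eqref{known integral} and Lemma~\ref{isometry} we have $|u_f(n)|_p\leq1$ for all $n$, all $p\nmid N$ and all embeddings. Hence the $u_f(n)$ are integral over $\Z[1/N]$. Let $\sigma\in\Gal(\Qbar/F)$, and fix one $p\nmid N$ and one embedding. The sequence $\sigma u_f-u_f$ lies in $\BB$, since (2) holds for all embeddings. It is annihilated by $P(T_p)$, by \eqref{known integral}. Lemma~\ref{isometry} shows that it is zero, so $u_f$ has values in $F$. This proves (3). It is clear that (3) implies (2).
\end{proof}

\section{$p$-adic periods of normalized meromorphic modular forms}\label{periods}

We now place ourselves in the setting of \cite[Section~5]{ABS}. Let $G=\sum\lambda(n)q^n$ be a normalized newform of weight $2k$ for $\Gamma_0(N)$ with coefficient field $F$. Let $f\in H_{\frac32-k}$ have principal part defined over $F$, and suppose that $\xi(f)$ is a newform which corresponds to $G$. After scaling we may assume that $f\in H_{\frac32-k}(\OO_F)$. The normalized form
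\[
\zeta_f:=\eta_f-c_f^+(|\Delta|,\rho)\,G
\]
has first coefficient $0$, and all its coefficients lie in $F$ by \cite[Theorem~5.2]{ABS}.

We keep the notation of Section~\ref{frobenius} and put
\[
P_G(X):=X^2-\lambda(p)X+p^{2k-1}=(X-\alpha)(X-\beta),\qquad|\alpha|_p<1,\qquad a:=\chi(p)p^{k-1}.
\]
Comparing complex absolute values, we see that $P_G(a)\neq0$. We take $K$ large enough to contain $F$, $\alpha$ and $\kappa'$. The form $f_p:=f|T_p-\lambda(p)f$ is weakly holomorphic, so by Lemma~\ref{weakly}
\[
e_m:=c_{f_p}(p^{2m}|\Delta|,p^m\rho)\in\OO_F[1/N],\qquad E(X):=\sum_{m\geq0}e_mX^m.
\]
By \eqref{equivariance}, the numbers $u_m=u_f(p^m)$ solve the recursion
\begin{equation}\label{recursion}
p^{2k-1}u_{m+1}-\lambda(p)u_m+u_{m-1}=e_m\quad(m\geq0),\qquad u_{-1}:=au_0.
\end{equation}
Its solution with $u_0=t$ is $u_m=u_{\zeta_f+tG}(p^m)$. In terms of power series, \eqref{recursion} reads
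\begin{equation}\label{series}
P_G(X)\sum_{m\geq0}u_mX^m=XE(X)+u_0\,(p^{2k-1}-aX).
\end{equation}

\subsection{The $p$-adic periods}
The eigenvalues of $\Phi$ on the two ends of \eqref{gysin} are different. So there is a unique projection $\mathrm{pr}:\HH_\Sigma\to\HH_\emptyset$ which commutes with $\Phi$, and it is a polynomial in $\Phi$. Let $\langle\cdot,\cdot\rangle$ be the Poincar\'e pairing on $\HH_\emptyset$. The \emph{$p$-adic Abel--Jacobi invariant} is
\[
\AJ_p(\ZZ(f))(G):=\langle[\omega_G],\mathrm{pr}(e)\rangle,
\]
where $e\in\Fil^k\HH_\Sigma$ is any class with residue $\cl(\ZZ(f))$. Up to sign, this is the Bloch--Kato logarithm of the \'etale Abel--Jacobi class, evaluated at $\omega_G$, see \cite[Section~3]{BDP}.

The classes of level $\Gamma_0(N)$ in $\HH_\Sigma$ are those whose two pullbacks to the fibre square of $Y$ over the stack $\mathcal Y_0(N)$ agree. So they form a $\Phi$-stable subspace. Let $\HH(N)$ be the space of such classes in $\HH_\emptyset$. By multiplicity one there is a polynomial $\mathbf t$ over $F$ in the operators $T_\ell$, $\ell\nmid Mp$, which projects $\HH(N)$ onto its $G$-isotypic part $D_G$. The space $D_G$ has dimension two, and the Poincar\'e pairing on it is alternating and perfect. The operator $\varphi$ acts on $D_G$ with characteristic polynomial $P_G$, see \cite{Sc2,Sa}.

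We put $\delta:=\mathbf t\,\mathrm{pr}[\omega_{\zeta_f}]\in D_G$. Since $\mathbf t$ is self-adjoint, Lemma~\ref{hodge} gives
\begin{equation}\label{AJ delta}
\langle[\omega_G],\delta\rangle=\kappa'\AJ_p(\ZZ(f))(G).
\end{equation}
Let $C_\alpha$ be a non-zero linear form on $D_G$ with $C_\alpha\circ\varphi=\alpha C_\alpha$. We will see that it is unique up to a scalar. The \emph{$p$-adic periods} of $\zeta_f$ and $G$ are
\[
(\zeta_f,C_\alpha):=C_\alpha(\delta),\qquad(G,C_\alpha):=C_\alpha([\omega_G]).
\]

Let $\Lambda:=\OO_K[[X]][1/p]$ be the ring of power series over $K$ with bounded coefficients. For $v\in D_G$ choose a $K$-valued sequence $u$ representing $\uu(v)$. Since $P_G(\varphi)v=0$, Lemma~\ref{expansion} shows that $P_G(X)\sum_mu(p^m)X^m$ lies in $\Lambda$. Its class $R(v)\in\Lambda/P_G\Lambda$ does not depend on the choice of $u$.

\begin{lemma}\label{R}
We have
\[
R(\varphi v)=XR(v),\qquad R([\omega_G])=p^{2k-1}-aX,\qquad R(\delta)=XE(X).
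\]
If $G$ is non-ordinary, then $R$ is an isomorphism, and $[\omega_G],\varphi[\omega_G]$ is a basis of $D_G$.
\end{lemma}

\begin{proof}
The first formula follows from Lemma~\ref{expansion}(2). The second follows from Lemma~\ref{expansion}(1), by subtracting the cases $u_0=1$ and $u_0=0$ of \eqref{series}. The third follows from the case $u_0=0$, once we know that $\uu(\delta)=u_{\zeta_f}$ in $\mathcal S/\BB$.

To see this, write $[\omega_{\zeta_f}]=v_0+v_1$ with $v_0=\mathrm{pr}[\omega_{\zeta_f}]\in\HH(N)$. Then $\Phi v_1=p^{sk}v_1$, so $\uu(v_1)$ is annihilated by $V^s-p^{sk}$. On the other hand, $\uu(v_1)=u_{\zeta_f}-\uu(v_0)$. Here $u_{\zeta_f}$ is annihilated by $P_G(V)$, by \eqref{congruence relation} and because $(T_p-\lambda(p))u_{\zeta_f}=u_{f_p}\in\BB$. The class $\uu(v_0)$ is annihilated by the characteristic polynomial of $\varphi$, evaluated at $V$. All zeros of these two polynomials have absolute value $p^{k-\frac12}$. Hence $\uu(v_1)=0$, that is, $\uu(v_0)=u_{\zeta_f}$.

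Every class in $\HH(N)$ is represented by a weakly holomorphic form of level $N$, compatibly with the Hecke operators, see \cite{KS}. So $\uu$ commutes with $\mathbf t$ on $\HH(N)$, by \eqref{equivariance} and Lemma~\ref{expansion}(1). This gives $\uu(\delta)=\mathbf t\,u_{\zeta_f}$. Finally, $\mathbf t\,u_{\zeta_f}-u_{\zeta_f}=u_{f|\mathbf t-f}$ lies in $\BB$ by Lemma~\ref{weakly}, since $f|\mathbf t-f$ is weakly holomorphic with polar part over $F$.

If $G$ is non-ordinary, then $\Lambda/P_G\Lambda=K[X]/(P_G)$ by Weierstrass division. The polynomial $p^{2k-1}-aX$ takes the non-zero values $\alpha(\beta-a)$ and $\beta(\alpha-a)$ at $\alpha$ and $\beta$, so it is a unit in this ring. Therefore $R([\omega_G])$ and $R(\varphi[\omega_G])$ form a basis, and the last claim follows.
\end{proof}

The lemma shows that $C_\alpha$ is unique up to a scalar. This is clear if $\alpha\neq\beta$. If $\alpha=\beta$, then $G$ is non-ordinary, so $\varphi$ is not a scalar on $D_G$.

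\subsection{The period formula and the converse theorem}
For $N=1$ the next two results give Theorems~\ref{intro period} and~\ref{intro converse}.

\begin{theorem}\label{period}
We have $(G,C_\alpha)\neq0$ and
\[
-\frac{(\zeta_f,C_\alpha)}{(G,C_\alpha)}=\frac{E(\alpha)}{a-\beta}.
\]
This number equals $c_f^+(|\Delta|,\rho)$ if the $u_f(p^m)$ are algebraic and $p$-adically bounded. In particular, it equals $c_f^+(|\Delta|,\rho)$ if $\ZZ(f)\sim_{\mathrm{alg}}0$.
\end{theorem}

\begin{proof}
Since $|\alpha|_p<1$ and $P_G(\alpha)=0$, elements of $\Lambda/P_G\Lambda$ can be evaluated at $\alpha$. By Lemma~\ref{R} we may take $C_\alpha(v)=R(v)(\alpha)$. Then $(G,C_\alpha)=\alpha(\beta-a)\neq0$ and $(\zeta_f,C_\alpha)=\alpha E(\alpha)$, which gives the formula. If the $u_f(p^m)$ are algebraic and bounded, we may put $X=\alpha$ in \eqref{series}, and we get $0=\alpha E(\alpha)+u_f(1)\alpha(\beta-a)$. The last statement follows from Theorem~\ref{integral}.
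\end{proof}

\begin{theorem}\label{converse}
Suppose that $G$ is non-ordinary. Then $\langle[\omega_G],\varphi[\omega_G]\rangle\neq0$ and
\begin{equation}\label{AJ formula}
\sum_{m\geq0}\big(\lambda(p^m)-a\lambda(p^{m-1})\big)e_m=\frac{\kappa'P_G(a)}{\langle[\omega_G],\varphi[\omega_G]\rangle}\,\AJ_p(\ZZ(f))(G).
\end{equation}
Both sides vanish if and only if the recursion \eqref{recursion} has a bounded solution in $\Qbar_p$. In particular, they vanish if the coefficients $c_f^+(p^{2m}|\Delta|,p^m\rho)$ are algebraic and $p$-adically bounded.
\end{theorem}

\begin{proof}
By Lemma~\ref{R} the classes $[\omega_G]$ and $\varphi[\omega_G]$ form a basis of $D_G$, so they pair non-trivially. Write $\delta=x[\omega_G]+y\varphi[\omega_G]$ with $x,y\in K$. By \eqref{AJ delta}, the right-hand side of \eqref{AJ formula} equals $P_G(a)y$.

Applying $R$ gives $XE(X)\equiv(p^{2k-1}-aX)(x+yX)$ modulo $P_G$. We have $(X-a)(p^{2k-1}-aX)\equiv P_G(a)X$, and $X$ is invertible modulo $P_G$. Hence
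\[
(X-a)E(X)\equiv P_G(a)(x+yX)\pmod{P_G}.
\]
By the Hecke recursion, the coefficient of $X$ in the remainder of $X^m$ modulo $P_G$ is $\lambda(p^{m-1})$. It tends to $0$, since $G$ is non-ordinary. Comparing the coefficients of $X$ proves \eqref{AJ formula}.

Let $t\in\Qbar_p$, and enlarge $K$ to contain it. By \eqref{series}, the solution with $u_0=t$ is bounded if and only if $XE(X)+t(p^{2k-1}-aX)\in P_G\Lambda$. This means that $R(\delta+t[\omega_G])=0$. As $R$ is injective, it holds if and only if $y=0$ and $t=-x$.
\end{proof}

\begin{remark}
At an ordinary prime the recursion always has a bounded solution, namely the one with $u_0=E(\alpha)/(a-\beta)$. Indeed, the right-hand side of \eqref{series} is then divisible by $X-\alpha$ in $\Lambda$, and $X-\beta$ is a unit. So the existence of a bounded solution carries information only at non-ordinary primes.
\end{remark}

\section{Outlook: Transcendence and derivatives of $L$-functions}\label{outlook}

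We keep the setting of Section~\ref{periods}. Suppose that $\Delta$ is prime to $N$. The height of $\ZZ(f)$ is then a non-zero multiple of $L'(G,\chi,k)$, see \cite{Zh} and \cite[Theorem~1.7]{Du}. If the height pairing is non-degenerate on Heegner cycles, as is conjectured, then Theorem~\ref{integral} shows that $L'(G,\chi,k)=0$ implies $c_f^+(|\Delta|,\rho)\in\OO_F[1/N]$.

For the opposite implication two steps are missing. One has to pass from algebraicity to integrality, and from the vanishing of the Abel--Jacobi invariant to the vanishing of the cycle. We cannot do either unconditionally. The first step follows from Grothendieck's period conjecture. Choose $\Sigma$ stable under $\Gal(\Qbar/\Q)$, so that $\HH_\Sigma$ is a Nori motive over $\Q$. The conjecture states that the comparison isomorphism between its de Rham and Betti realizations is Zariski dense over $\Q$ in the torsor of tensor isomorphisms between these realizations, see \cite{HM}.

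\begin{proposition}
Assume the period conjecture for $\HH_\Sigma$. If $c_f^+(|\Delta|,\rho)$ is algebraic, then $u_f\in\BB$ for all $p\nmid M$ and all embeddings. If the conjecture is assumed for every $M$, then either $c_f^+(|\Delta|,\rho)$ is transcendental, or all $c_f^+(n^2|\Delta|,n\rho)$ lie in $\OO_F[1/N]$.
\end{proposition}

\begin{proof}
If $c_f^+(|\Delta|,\rho)$ is algebraic, then $v:=[\omega_{\eta_f}]$ is defined over $\Qbar$. The coefficients of $f$ are real, since $f(\tau)$ and $\overline{f(-\overline\tau)}$ have the same polar part. So the involution $F_\infty$ induced by complex conjugation on complex points maps $v$ to its conjugate in Betti cohomology. By Lemma~\ref{hodge}, $v$ is a multiple of a real class, and hence $F_\infty v=\pm v$.

This is a system of linear equations over $\Qbar$ for the comparison isomorphism. Let $\mathcal G^0$ be the identity component of the motivic Galois group. By the conjecture, the same equations hold for $gv$ for every $g\in\mathcal G^0(\C)$. So the span $\NN$ of $\mathcal G^0(\C)v$ lies in one eigenspace of $F_\infty$. The group $\mathcal G^0$ contains the Mumford--Tate group. Therefore $\NN\cap\HH_\emptyset$ is the sum of its parts of type $(2k-1,0)$ and $(0,2k-1)$. As $F_\infty$ interchanges these types, we get $\NN\cap\HH_\emptyset=0$.

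In de Rham cohomology, $\NN$ is defined over $\Qbar$. The $p$-adic comparison theorem extends to Nori motives \cite{DN}, so $\Phi$ is a point of the de Rham form of the motivic Galois group. Hence a power of $\Phi$ preserves $\NN$, and after an unramified extension of $K$ so does $\Phi$ itself. The proof of Theorem~\ref{integral} now applies with this space $\NN$.
\end{proof}

Under the period conjecture, $c_f^+(|\Delta|,\rho)$ is therefore transcendental as soon as the series in \eqref{AJ formula} is non-zero for one non-ordinary prime. When the series is non-zero, finitely many coefficients of the weakly holomorphic form $f_p$ suffice to verify this.

\end{document}
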